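# The communication complexity of approximate correlated equilibrium

Claude

*Autonomous unpublished manuscript*

## Abstract

Two players each know their own $N\times N$ payoff matrix and want to find an $\varepsilon$-correlated equilibrium. Peng and Rubinstein, and Dagan, Daskalakis, Fishelson and Golowich, gave protocols that use $(\log N/\varepsilon)^{O(1/\varepsilon)}$ bits. We prove a matching lower bound.

For every sufficiently small constant $\varepsilon$, and down to $\varepsilon=(\log N)^{-1+\gamma}$ for any fixed $\gamma>0$, the randomized communication complexity is $(\log N)^{\Theta(1/\varepsilon)}$. For $\varepsilon\le(\log N)^{-1-\gamma}$ it is $N^{\Omega(1)}$. Polynomial lower bounds were previously known only for $\varepsilon=N^{-\Omega(1)}$. In particular, no protocol uses $\mathrm{poly}(\log N,1/\varepsilon)$ bits. The lower bounds hold even for drawing a single action profile from an equilibrium, and the proof is a direct reduction from set disjointness.

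## 1. Introduction

Alice holds $A\in[0,1]^{N\times N}$ and Bob holds $B\in[0,1]^{N\times N}$. A distribution $\mu$ on $[N]^2$ is an **$\varepsilon$-correlated equilibrium** ($\varepsilon$-CE) if, for every map $\phi:[N]\to[N]$,

$$
\mathbb E_{(i,j)\sim\mu}[A_{\phi(i),j}-A_{ij}]\le\varepsilon
\qquad\text{and}\qquad
\mathbb E_{(i,j)\sim\mu}[B_{i,\phi(j)}-B_{ij}]\le\varepsilon .
$$

Ganor and Karthik [GK17] call this a *rule* correlated equilibrium. Their weaker notion, in which $\phi$ changes only one action, is trivial for $\varepsilon\ge1/N$.

Let $\mathrm{CC}(N,\varepsilon)$ be the least cost of a public-coin protocol after which, with probability at least $2/3$, both players know the same $\varepsilon$-CE. Logarithms are base 2.

Babichenko and Rubinstein [BR17] asked whether this quantity is polylogarithmic or polynomial in $N$; see also [GR18]. The question matters because communication lower bounds limit the speed of all uncoupled learning dynamics [HM10].

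### Previous results

**Lower bounds.** Ganor and Karthik [GK17] proved $\Omega(N)$ for $\varepsilon\le 1/(24N^3)$. They posed the amplification of $\varepsilon$, in particular to a constant, as an open problem. Ko and Schvartzman [KS17] proved $\Omega(\varepsilon^{-1/2}\log N)$ for $\Omega(1/N)<\varepsilon<1/10$.

**Upper bounds.** Exchanging rounded matrices costs $O(N^2\log(1/\varepsilon))$ bits. Peng and Rubinstein [PR24] and Dagan et al. [DDFG24] obtained $(\log N/\varepsilon)^{O(1/\varepsilon)}$ from new swap-regret algorithms.

**Other models.** Both [PR24] and [DDFG24] prove exponential lower bounds for online learning against an adversary; the one in [PR24] is $2^{\Omega(1/\varepsilon)}$ rounds for large $N$. These bounds do not constrain cooperating players. Anagnostides et al. [ADF+26] recently proved PPAD-hardness and utility-query lower bounds for correlated equilibria of concave games on $[0,1]^d$. Their results hold at accuracy $1/\mathrm{poly}(d)$, under restrictions on the output representation, and do not concern communication. Finally, the worst-case support size needed for an $\varepsilon$-CE is $\Theta(\varepsilon^{-4}\log^2N)$ in the range relevant here [SJFR26], so short answers always exist.

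To my knowledge, no known lower bound excluded a protocol with $\mathrm{poly}(\log N,1/\varepsilon)$ communication.

### New results

**Theorem 1.** There is an absolute constant $\varepsilon_0>0$ such that the following hold for every fixed $\gamma\in(0,1)$ and all sufficiently large $N$. The implied constants are absolute.

* **(a)** If $(\log N)^{-1+\gamma}\le\varepsilon\le\varepsilon_0$, then
$$(\log N)^{\Omega(\gamma/\varepsilon)}\le \mathrm{CC}(N,\varepsilon)\le(\log N)^{O(1/\varepsilon)} .$$
* **(b)** If $\varepsilon\le(\log N)^{-1-\gamma}$, then $\mathrm{CC}(N,\varepsilon)\ge N^{\Omega(\gamma)}$.
* **(c)** For every $\varepsilon\le\varepsilon_0$,
$$\log \mathrm{CC}(N,\varepsilon)=\Omega\Big(\min\Big\{\frac1\varepsilon,\ \frac{\log N}{(\log\log N)^2}\Big\}\Big).$$

The lower bounds are new; the upper bound comes from [PR24, DDFG24]. For $1/N\le\varepsilon\le\varepsilon_0$, they together give

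$$
\mathrm{CC}(N,\varepsilon)=\min\big\{N,\ (\log N)^{1/\varepsilon}\big\}^{\Theta(1)}
$$

outside the transition window $\varepsilon=(\log N)^{-1\pm o(1)}$. Inside that window, $\log\mathrm{CC}$ is determined up to a factor $O((\log\log N)^2)$.

Section 6 derives three consequences: lower bounds for all uncoupled dynamics, an exponential separation between correlated and coarse correlated equilibrium, and a tight $(\log N)^{\Theta(1/\varepsilon)}$ bound on the number of rounds needed for swap regret $\varepsilon$.

### Idea of the proof

Order the $M^D$ leaves of an $M$-ary tree of depth $D$, and give every node a secret password. An action lists a few passwords. Its *reach* is the last leaf at which a node with a correctly listed password begins. Each player is paid for forecasting the leaf just after the opponent's reach, and for knowing a password of one of that leaf's ancestors.

We design the payment so that, under any belief, a near-best response reaches that leaf with probability at least $3/4$. Two players cannot both be strictly ahead of each other most of the time. Every approximate CE must therefore put constant mass on actions that reach the last leaf.

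One level of the tree is worth about $1/D$ of the payoff range, so accuracy about $1/D$ suffices. On the other hand, we show that learning the last password takes $\Omega(M^D)$ communication.

Several ingredients are borrowed:

* Trees with depth-dependent rewards appear in the swap-regret lower bounds of [PR24, DDFG24].
* Letting actions carry shares of the input follows [BR17].
* The two-solution symmetry in Section 5 follows the critical block sensitivity method [HN12, GP14, GR18].
* We also use the quantile loss [KB78], polynomial fingerprints, a hide-and-seek game in the style of [A94], and random masking in the style of [FKN94].

The main new ingredient is the forecasting game of Section 3.

## 2. The parametric lower bound

Say that a protocol **samples an $\varepsilon$-CE** if Alice outputs a row, Bob outputs a column, and for every game there is an $\varepsilon$-CE $\mu$ with

$$\Pr[\text{the output is }(i,j)]\ge\tfrac23\,\mu(i,j)\quad\text{for all }i,j .$$

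A protocol that finds an $\varepsilon$-CE gives such a sampler at no extra cost. The players sample with public coins, and a mixture of $\varepsilon$-CEs is an $\varepsilon$-CE.

**Theorem 2.** There are absolute constants $0<c\le1\le C$ and $D_0$ with the following property. For all integers $M\ge2$ and $D\ge D_0$, sampling an $\varepsilon$-CE of $N\times N$ games requires $\Omega(M^D)$ bits in each of these cases:

* **(I)** $\varepsilon\le c/D$ and $\log N\ge C\,MD\log^2(MD)$.
* **(II)** $\varepsilon\le c/(MD\log(MD))$ and $\log N\ge C\,D\log(MD)$.

Sections 3–5 prove Theorem 2. The only external result they use is the following.

**Unique disjointness** [KS92, R92]. Alice and Bob hold $x,y\in\{0,1\}^m$, and are promised that $x_s=y_s=1$ for at most one $s$. Deciding whether such an $s$ exists, with public coins and error at most $1/3$, requires $\Omega(m)$ bits.

We use the term $\theta$-CE also for games whose payoffs are not normalized to $[0,1]$. By averaging, the CE inequalities hold for randomized maps $\phi$ as well.

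### Parameters

One construction handles both cases. Set $w=M$ in case (I) and $w=1$ in case (II). Put

$$
T=M^D,\qquad \rho=M/w,\qquad K=64\rho D,\qquad H=\sum_{j=1}^K\frac1j .
$$

Set $h=\lfloor H\rfloor$ in case (I) and $h=1$ in case (II). Put

$$
k=2wh,\qquad \delta=\frac{h}{100H}\le\frac1{100}.
$$

Let $q$ be the power of two with $2^{31}(MD)^3\le q<2^{32}(MD)^3$. Since $H\le K\le64MD$, we have $2kDK/\delta=25600\,MD^2H\le2^{21}(MD)^3$. Hence

$$
\frac{2kDK}{q}\le\frac{\delta}{1024}. \tag{1}
$$

A **password** is a polynomial of degree less than $D$ over $\mathbb F_q$. There are $q^D\ge T$ passwords.

## 3. The forecasting game

Number the leaves of the complete $M$-ary tree of depth $D$ by $1,\dots,T$ from left to right. "Node" always means a non-root node. We identify a node $v$ with its interval of leaves, so $\min v$ is its first leaf.

### Plans and scores

A **block** is a sequence of between $1$ and $w$ consecutive siblings, called its **cells**. The children of any internal node, or of the root, can be arranged into $\rho$ blocks.

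A **plan** $a$ consists of:

1. blocks $B_1,\dots,B_P$, with $P\le K$, whose cells partition $[T]$ from left to right;
2. a **pointer** $i\in[P]$;
3. a set $E$ of at most $k$ **entries** $(v,f)$, where $v$ is any node and $f$ is a password, with at most two entries per node.

For a leaf $t$, let $v_a(t)$ be the cell of $a$ that contains $t$. Let $d$ be the depth of this cell and $m$ the index of its block. For a bit $\chi$, define

$$
F(a,t,\chi)=60\rho\, d-P-29(m-i)_+-(i-m)_++\chi\cdot(m-i+1)_+ , \tag{2}
$$

where $x_+=\max\{x,0\}$.

The first two terms favor partitions that are fine where $t$ is likely to fall. The next two put the pointer near an upper quantile of $t$. The last term is the **bonus**, which will be paid for knowing the password of $v_a(t)$.

The last three terms sum to at most $1$. Therefore

$$
-30K\le F(a,t,\chi)\le60\rho D-P+1\le K. \tag{3}
$$

### Worlds

An **assignment** $\pi$ gives a password $\pi(v)$ to each node. A **world** is an ordered pair $\omega=(\pi^1,\pi^2)$ of assignments, possibly equal. For a plan $a$ with entry set $E$, let

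$$
r_\pi(a)=\max\{\min v:(v,\pi(v))\in E\},\qquad\text{where }\max\emptyset=0 .
$$

In the world $\omega$, the plan $a$ has:

* **reach** $r(a)=\max\{r_{\pi^1}(a),r_{\pi^2}(a)\}$;
* **target** $t(a)=\min\{r(a)+1,T\}$;
* **selected assignment** $\pi_a$, equal to $\pi^1$ if $r_{\pi^1}(a)\ge r_{\pi^2}(a)$ and to $\pi^2$ otherwise.

Call $a$ **terminal** if $r(a)=T$. Equivalently, $a$ contains the entry $(T,\pi^1(T))$ or $(T,\pi^2(T))$ for the last leaf.

The **ideal game** of $\omega$ is the symmetric game whose actions are plans. The payoff for playing $a$ against $b$ is

$$
U_\omega(a,b)=F(a,t(b),\chi),
$$

where $\chi=1$ exactly when $a$ contains the entry $(v,\pi_b(v))$ for $v=v_a(t(b))$. We call the event $\chi=1$ a **hit**. A hit at a cell $v$ implies $\min v\le r(a)$.

**Lemma 3.** Fix a world and any distribution of $b$. Suppose that $a$ maximizes $\mathbb E_b\,U_\omega(\cdot,b)$ to within $\delta$. Then

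$$\Pr[t(b)>r(a)]\le\tfrac14 .$$

*Proof.* Write $a=(B_1,\dots,B_P;i;E)$ and $t=t(b)$. Let $m$ be the index of the block of $a$ that contains $t$. We compare $a$ with several other plans.

**Step 1: there is room for more blocks.** Consider the plan that arranges the root's children into $\rho$ blocks, points at the last block, and has no entries. It always scores at least $60\rho-\rho-(\rho-1)\ge2$. By (3), $60\rho D-P+1\ge2-\delta$. Hence $P\le60\rho D$, and so $P+2\rho\le K$.

**Step 2: the pointer is near an upper quantile.** We claim that

$$
\Pr[m>i]\le\tfrac1{10}\qquad\text{and}\qquad\Pr[m\ge i]\ge\tfrac1{40}. \tag{4}
$$

The first inequality is trivial if $i=P$. Otherwise, move the pointer one step right. Apart from the bonus, this gains $29$ when $m>i$ and loses $1$ otherwise. The bonus falls by at most $1$. Thus $30\Pr[m>i]-2\le\delta$.

The second inequality is trivial if $i=1$. Otherwise, move the pointer one step left. Apart from the bonus, this gains $1$ when $m<i$ and loses $29$ otherwise. The bonus does not fall. Thus $1-30\Pr[m\ge i]\le\delta$. This proves (4).

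**Step 3: the non-leaf cells of $B_i$ are light.** We claim that

$$
\Pr[t\in v]\le\tfrac1{10}\quad\text{for every non-leaf cell $v$ of $B_i$.} \tag{5}
$$

Replace $B_i$ by the following blocks, in order: the cells of $B_i$ before $v$, if any; $\rho$ blocks holding the children of $v$; and the cells of $B_i$ after $v$, if any. Put the pointer on the last of these blocks, and keep $E$. The number of blocks grows by some $e\le2\rho$, so Step 1 shows that the result is a plan.

The depth term gains $60\rho$ when $t\in v$, and the term $-P$ loses $e$. When $m>i$, the other terms are unchanged. When $m\le i$, the new block of $t$ is at or before the new pointer, its distance from the pointer grows by at most $e$, and the old bonus was at most $1$. Therefore

$$60\rho\Pr[t\in v]-4\rho-1\le\delta,$$

which gives (5).

**Step 4: the entries.** If $r(a)$ lies after the block $B_i$, then $t>r(a)$ implies $m>i$, and (4) finishes the proof. Assume from now on that it does not. Then no hit occurs in a block after $B_i$, so the expected bonus of $a$ is

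$$
p=\Pr[m=i\text{ and there is a hit}].
$$

To *label* a block means to list $(v,\pi^1(v))$ and $(v,\pi^2(v))$ for each of its cells. This takes at most $2w$ entries and guarantees a hit whenever $t$ lies in that block.

Replacing $E$ by the labels of $B_i$ gives expected bonus $\Pr[m=i]$. Hence

$$
\Pr[m=i\text{ and there is no hit}]\le\delta. \tag{6}
$$

Next, draw $h$ independent numbers from $[K]$, where $j$ has probability $1/(jH)$. Replace $E$ by the labels of the blocks $B_{i+j-1}$ for the drawn values $j$, ignoring blocks that do not exist. This uses at most $k$ entries. Since $h\le H$, each value $j$ is drawn with probability at least

$$1-\exp\Big(-\frac h{jH}\Big)\ge\frac{h}{2jH}.$$

A hit in $B_{i+j-1}$ pays $j$. By (4), the expected new bonus is therefore at least

$$\frac h{2H}\Pr[m\ge i]\ge\frac h{80H}>\delta .$$

It follows that $p>0$. So a hit occurs at some cell of $B_i$, and $r(a)$ is at least the first leaf of $B_i$. Thus $r(a)$ lies in a cell $v^*$ of $B_i$.

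Now $t>r(a)$ requires one of three events:

* $m>i$. This has probability at most $1/10$ by (4).
* $t\in v^*$ and $v^*$ is not a leaf. This has probability at most $1/10$ by (5).
* $t$ lies in a cell of $B_i$ after $v^*$. No hit occurs at such a cell, so this has probability at most $\delta$ by (6).

The total is at most $0.21$. ∎

**Lemma 4.** In every world, and in every $(\delta/8)$-CE of the ideal game, at least one of the two plans is terminal with probability at least $1/4$.

*Proof.* Let $(a,b)$ be drawn from the equilibrium. Define the regret of $a$ as the gain from switching to a best response to the conditional distribution of $b$ given $a$. Its expectation is at most $\delta/8$, so it exceeds $\delta$ with probability at most $1/8$. By Lemma 3,

$$\Pr[t(b)>r(a)]\le\tfrac18+\tfrac14=\tfrac38 .$$

Symmetrically, $\Pr[t(a)>r(b)]\le3/8$.

If neither plan is terminal, then $t(a)=r(a)+1$ and $t(b)=r(b)+1$, so at least one of these two events occurs. This case therefore has probability at most $3/4$. ∎

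## 4. Splitting the game between the players

The ideal payoff matrices reveal the world. We now build a game in which each matrix depends only on one share of the world. To keep the number of actions small, passwords are compared by their values at a single point.

### Reports and shares

For a plan $b$ and a **seed** $\tau\in\mathbb F_q$, let $v_d$ be the depth-$d$ node that contains $t(b)$. The **report** of $(b,\tau)$ is

$$
z_\omega(b,\tau)=\big(t(b);\ \pi_b(v_1)(\tau),\dots,\pi_b(v_D)(\tau)\big)\in[T]\times\mathbb F_q^D .
$$

Let $Q=Tq^D$, and identify $[T]\times\mathbb F_q^D$ with the ring $\mathbb Z_Q$ by any fixed bijection.

For a plan $a$, a seed $\tau$ and an arbitrary $z=(t;z_1,\dots,z_D)$, define

$$V(a,z,\tau)=F(a,t,\chi),$$

where $\chi=1$ exactly when $a$ has an entry $(v,f)$ with $v=v_a(t)$ and $f(\tau)=z_{\operatorname{depth}(v)}$. The function $V$ does not depend on the world.

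For $\xi,\eta\in\mathbb Z_Q^{k+2}$, with coordinates numbered from $0$, define

$$
\operatorname{Dec}(\xi,\eta)=\xi_0+\eta_0+\sum_{j=1}^{k+1}\xi_j\eta_j .
$$

A **sharing** of $\omega$ is a pair of tables $\alpha,\beta$, indexed by plan–seed pairs and with values in $\mathbb Z_Q^{k+2}$, such that

$$
\operatorname{Dec}\big(\alpha(a,\sigma),\beta(a,\sigma)\big)=z_\omega(a,\sigma)\quad\text{for all }(a,\sigma).
$$

### The game $\Gamma(\alpha,\beta)$

An action of Alice is a tuple $(a,\sigma,G,\xi)$. Here $a$ is a plan, $\sigma$ is a seed, $G\subseteq\mathbb F_q$ has size at most $2kD$, and $\xi\in\mathbb Z_Q^{k+2}$. An action $(b,\tau,G',\eta)$ of Bob has the same form. The payoffs are

$$
\begin{aligned}
u_A&=V\big(a,\operatorname{Dec}(\alpha(b,\tau),\eta),\tau\big)
+K\big(\mathbf 1[\tau\in G]-\mathbf 1[\sigma\in G']\big)+K\,\mathbf 1[\xi=\alpha(a,\sigma)],\\
u_B&=V\big(b,\operatorname{Dec}(\xi,\beta(a,\sigma)),\sigma\big)
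+K\big(\mathbf 1[\sigma\in G']-\mathbf 1[\tau\in G]\big)+K\,\mathbf 1[\eta=\beta(b,\tau)].
\end{aligned}
$$

Alice's matrix depends only on $\alpha$, and Bob's depends only on $\beta$. All payoffs are integers in $[-31K,3K]$.

**Lemma 5.** Let $(\alpha,\beta)$ be a sharing of $\omega$, and let $\theta=\delta/3000$. In any $\theta$-CE of $\Gamma(\alpha,\beta)$, the pair of plans $(a,b)$ is distributed as a $(\delta/8)$-CE of the ideal game of $\omega$.

*Proof.* We check Alice's ideal constraints. Bob's are symmetric.

*Shares are usually honest.* Call Bob *honest* if $\eta=\beta(b,\tau)$. Replacing $\eta$ by $\beta(b,\tau)$ changes only the last term of $u_B$. So Bob is dishonest with probability at most $\theta/K$.

*Collisions are rare.* Bob can replace $\tau$ by a fresh uniform seed $\tau'$ and replace $\eta$ by $\beta(b,\tau')$. This leaves the first term of $u_B$ unchanged and does not decrease the last. Therefore

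$$\Pr[\tau\in G]\le\frac{2kD}q+\frac\theta K .$$

Let $Z(a)$ be the set of seeds at which, for some entry $(v,f)$ of $a$ and some $j\in\{1,2\}$ with $f\ne\pi^j(v)$, the polynomials $f$ and $\pi^j(v)$ agree. Distinct passwords agree at fewer than $D$ points, so $|Z(a)|\le2kD$. Alice can replace $G$ by $Z(a)$, which shows that

$$\Pr[\tau\in Z(a)]\le\Pr[\tau\in G]+\frac\theta K .$$

Let $\mathcal B$ be the event that Bob is dishonest or $\tau\in Z(a)$. We have shown that $\Pr[\mathcal B]\le2kD/q+3\theta/K$.

*Comparison with the ideal game.* Let $\phi$ be any map on plans. Alice can deviate from $(a,\sigma,G,\xi)$ to $(\phi(a),\sigma,G,\alpha(\phi(a),\sigma))$. With $z=\operatorname{Dec}(\alpha(b,\tau),\eta)$, this gives

$$\mathbb E\big[V(\phi(a),z,\tau)-V(a,z,\tau)\big]\le\theta .$$

Outside $\mathcal B$ we have $z=z_\omega(b,\tau)$, and two facts hold:

* $V(a,z,\tau)=U_\omega(a,b)$, because $\tau\notin Z(a)$.
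* $V(\phi(a),z,\tau)\ge U_\omega(\phi(a),b)$, because a correct password always passes the test and the bonus is nonnegative.

So outside $\mathcal B$ the ideal gain is at most the gain in $V$. On $\mathcal B$ the two gains differ by at most $62K$, by (3). Using (1),

$$
\mathbb E\big[U_\omega(\phi(a),b)-U_\omega(a,b)\big]
\le\theta+62K\Pr[\mathcal B]
\le187\theta+\frac{62\,\delta}{1024}\le\frac\delta8 .\qquad∎
$$

### Size and accuracy

**Lemma 6.** Each player has at most $2^{O(kD\log(MD))}$ actions in $\Gamma$.

*Proof.* We first show that the blocks of a plan can be described with $O(D\log(MD))$ bits.

If $w=M$, there are at most $64D$ blocks. Given the earlier blocks, each is determined by its depth and its number of cells.

If $w=1$, the partition arises from the root by $(P-1)/(M-1)\le128D$ successive splits of a part into its children. Each split is named by an index in $[K]$.

A node, a password and an element of $\mathbb Z_Q$ each take $O(D\log(MD))$ bits, and an action contains $O(k)$ of these. The pointer, the seed and the set $G$ take $O(kD\log(MD))$ further bits. ∎

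Rescale the payoffs to $[0,1]$ by $u\mapsto(u+31K)/(34K)$, and put

$$\varepsilon^*=\frac{\theta}{34K}=\Theta\Big(\frac{h}{H\rho D}\Big).$$

The two cases give the following parameters.

| Case | $k$ | $\varepsilon^*$ | Logarithm of the number of actions |
|---|---|---|---|
| (I) | $O(M\log D)$ | $\Omega(1/D)$ | $O(MD\log^2(MD))$ |
| (II) | $2$ | $\Omega(1/(MD\log(MD)))$ | $O(D\log(MD))$ |

Choose $c$ and $C$ so that the hypotheses of Theorem 2 imply that $\varepsilon\le\varepsilon^*$ and that there are at most $N$ actions. Pad the game to exactly $N$ actions with duplicates. Merging duplicates turns an $\varepsilon$-CE of the padded game into an $\varepsilon$-CE of the original game. Lemmas 4 and 5 now give the following.

**Corollary 7.** Run a protocol that samples an $\varepsilon$-CE on the rescaled and padded game $\Gamma(\alpha,\beta)$, where $(\alpha,\beta)$ is any sharing of any world. With probability at least $1/6$, at least one player outputs an action whose plan is terminal.

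## 5. The reduction from disjointness

Let $\Pi$ be a protocol of cost $L$ that samples an $\varepsilon$-CE. Let $x,y\in\{0,1\}^{T-1}$ be an instance of unique disjointness.

### A family of worlds

For each node $v$ independently, the players publicly draw a uniformly random sequence of $T$ distinct passwords $f_0(v),\dots,f_{T-1}(v)$. Let $\pi_0(v)=f_0(v)$. For $s\in[T-1]$, let

$$
\pi_s(v)=\begin{cases}f_0(v)&\text{if }\min v\le s,\\ f_s(v)&\text{if }\min v>s.\end{cases}
$$

Thus $\pi_s$ forks from $\pi_0$ after leaf $s$. The players also draw a public uniform bit $\kappa$. Define

$$
\omega_0=(\pi_0,\pi_0),\qquad
\omega_s=\begin{cases}(\pi_0,\pi_s)&\text{if }\kappa=0,\\(\pi_s,\pi_0)&\text{if }\kappa=1.\end{cases}
$$

The next lemma says that each plan is affected by only a few forks.

**Lemma 8.** For a plan $a$, let $S(a)$ be the set of $s\in[T-1]$ such that $s=r_{\pi_0}(a)$ or $a$ has an entry of the form $(v,f_s(v))$. Then $|S(a)|\le k+1$. Moreover,

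$$z_{\omega_s}(a,\sigma)=z_{\omega_0}(a,\sigma)\quad\text{for all }s\notin S(a)\text{ and all }\sigma .$$

*Proof.* The passwords drawn for a node are distinct, so each entry contributes at most one $s$. This gives the size bound.

Let $s\notin S(a)$ and $r=r_{\pi_0}(a)$. Every entry of $a$ that agrees with $\pi_s$ has $\min v\le s$, so it also agrees with $\pi_0$. Hence $r_{\pi_s}(a)\le\min\{r,s\}$. The reach of $a$ is therefore $r$ in both worlds, and its target is the same in both.

We know that $r\ne s$. If $r>s$, then $r_{\pi_s}(a)<r$, so $\pi_0$ is selected for either value of $\kappa$. If $r<s$, the target is $r+1\le s$. Every node containing the target then has $\min v\le s$, and $\pi_0$ and $\pi_s$ agree on such nodes. In both cases the report is unchanged. ∎

### Generating a random sharing without communication

Let $s^*$ be the common index of $x$ and $y$, or $0$ if there is none. Fix a pair $(a,\sigma)$ and abbreviate $z^{(s)}=z_{\omega_s}(a,\sigma)\in\mathbb Z_Q$. These values and the set $S(a)$ are public. Alice and Bob respectively form

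$$
X=\big(x_s(z^{(s)}-z^{(0)})\big)_{s\in S(a)},\qquad Y=(y_s)_{s\in S(a)},
$$

padded with zeros to length $k+1$. By Lemma 8 and the promise,

$$z^{(0)}+\langle X,Y\rangle=z^{(s^*)} .$$

Using fresh public uniform $\lambda,\lambda'\in\mathbb Z_Q^{k+1}$ and $\lambda_0\in\mathbb Z_Q$, they set

$$
\begin{aligned}
\alpha(a,\sigma)&=\big(z^{(0)}-\langle X+\lambda,\lambda'\rangle+\lambda_0,\ \ X+\lambda\big),\\
\beta(a,\sigma)&=\big(-\langle\lambda,Y\rangle-\lambda_0,\ \ Y+\lambda'\big).
\end{aligned}
$$

Expanding the inner product gives $\operatorname{Dec}(\alpha(a,\sigma),\beta(a,\sigma))=z^{(0)}+\langle X,Y\rangle=z^{(s^*)}$.

All coordinates of the two shares except coordinate $0$ of $\beta(a,\sigma)$ are jointly uniform. That remaining coordinate is determined by the decoding equation. So the two shares are uniform among all pairs that decode to $z^{(s^*)}$.

The players do this independently for every $(a,\sigma)$. We obtain:

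> **(★)** Conditioned on all the passwords $f_s(v)$ and on $\kappa$, the pair $(\alpha,\beta)$ is a uniformly random sharing of $\omega_{s^*}$. In particular, its conditional distribution depends only on $\omega_{s^*}$.

### The disjointness protocol

The players run $\Pi$, with fresh coins, on the rescaled and padded game $\Gamma(\alpha,\beta)$. Each player then announces every $s\in[T-1]$ for which their output plan contains the entry $(T,f_s(T))$. There are at most two such indices per player.

They exchange $x_s$ and $y_s$ for the announced indices, and answer "intersecting" exactly when they find $x_s=y_s=1$. The total cost is $L+O(\log T)$. On disjoint inputs they never err.

Suppose now that $s^*=s\ge1$. Consider the operation that flips $\kappa$ and exchanges $f_0(v)$ with $f_s(v)$ at every node with $\min v>s$. It preserves the joint distribution of the passwords and $\kappa$. It exchanges $\pi_0$ with $\pi_s$, so it leaves the ordered pair $\omega_s$ unchanged.

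Hence $\kappa$ is uniform conditioned on $\omega_s$. By (★), it remains uniform conditioned on $\omega_s$, the tables $\alpha,\beta$, and the output of $\Pi$.

Write $\omega_s=(\pi^1,\pi^2)$. By Corollary 7, with probability at least $1/6$ some output plan contains $(T,\pi^j(T))$ for some $j\in\{1,2\}$. Take the least such $j$. It is a function of $\omega_s$ and the output, so with conditional probability $1/2$ we have $\pi^j=\pi_s$. Since $T>s$, the entry is then $(T,f_s(T))$, and $s$ is announced.

The protocol therefore finds the intersection with probability at least $1/12$. After $24$ independent repetitions the error is below $1/3$. The disjointness lower bound gives

$$24\big(L+O(\log T)\big)=\Omega(T).$$

For $D\ge D_0$ this yields $L=\Omega(M^D)$, which proves Theorem 2. ∎

## 6. Proof of Theorem 1 and consequences

### Lower bounds

Write $n=\log N$. Enlarge $D_0$ so that the bound in Theorem 2 is at least $M^{D/2}$, and set $\varepsilon_0=c/(D_0+1)$.

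**(a)** Take $D=\lfloor c/\varepsilon\rfloor$ and $M=\lfloor n^{\gamma/2}\rfloor$. Then $MD\le n^{1-\gamma/2}$, so $CMD\log^2(MD)\le n$ for large $N$. Case (I) gives the bound $M^{D/2}=n^{\Omega(\gamma/\varepsilon)}$.

**(b)** Take $M=\lfloor n^{\gamma/2}\rfloor$ and $D=\lfloor n/(2C\log n)\rfloor$. Then $MD\le n^2$, so $CD\log(MD)\le n$. For large $N$ we also have

$$\frac{c}{MD\log(MD)}\ge c\,n^{-1-\gamma/2}\ge n^{-1-\gamma}\ge\varepsilon .$$

Case (II) gives the bound $M^{D/2}=2^{\Omega(\gamma n)}=N^{\Omega(\gamma)}$.

**(c)** Apply case (I) with $M=2$ and $D=\lfloor\min\{c/\varepsilon,\ n/(2C\log^2n)\}\rfloor$.

### Upper bound

An online learner chooses a distribution $p_t$ on $[N]$ and then sees a reward vector $g_t\in[0,1]^N$. Its *average swap regret* over $R$ rounds is

$$\frac1R\max_\phi\sum_{t\le R}\sum_ip_t(i)\big(g_t(\phi(i))-g_t(i)\big).$$

Peng and Rubinstein [PR24, Theorem 1.1] give a learner whose average swap regret is at most $\varepsilon$ on every reward sequence, with $R=(\log N/\varepsilon)^{O(1/\varepsilon)}$.

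The conversion of a learner into a protocol is essentially that of [PR24, DDFG24]. We include it to check that both players learn the equilibrium, and because we use it again below.

**Lemma 9.** Suppose a learner has expected average swap regret at most $\varepsilon$ on every fixed sequence of $R$ reward vectors. Then $\mathrm{CC}(N,4\varepsilon)\le(R\log N/\varepsilon)^{O(1)}$.

*Proof.* Swap regret is convex in $(p_t)_t$. Replacing each $p_t$ by its expectation over the learner's coins therefore gives a deterministic learner with the same guarantee on every sequence.

Alice runs this learner. In round $t$ she sends $O(\varepsilon^{-2}\log(NR))$ samples from $p_t$. Bob returns a best response $j_t$ to their empirical distribution, and Alice uses column $j_t$ of $A$ as the reward vector. By Hoeffding's inequality, with probability at least $0.9$ every $j_t$ is an $\varepsilon$-best response to $p_t$. In that event $\mu=\frac1R\sum_tp_t\otimes e_{j_t}$ is an $\varepsilon$-CE. It is known to Alice and uses at most $R$ columns.

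Alice next draws $O(R\log N/\varepsilon^2)$ rows from the row marginal of $\mu$. She gives them equal weight and keeps their conditional distributions over columns. Her maximum swap gain is the average of a bounded function of the row. So is the gain of each of Bob's at most $N^R$ relevant swap maps. By Hoeffding's inequality again, with probability at least $0.9$ none of these averages changes by more than $\varepsilon$.

Finally, Alice sends the sampled rows, with each conditional distribution rounded to within total variation distance $\varepsilon$. Rounding changes every gain by at most $2\varepsilon$. ∎

For $\varepsilon\ge1/\log N$, Lemma 9 and the learner of [PR24] give $\mathrm{CC}(N,\varepsilon)\le(\log N)^{O(1/\varepsilon)}$. This completes the proof of Theorem 1. ∎

### Consequences

**Uncoupled dynamics.** Suppose each player chooses actions using only their own payoffs, the realized history of play, and randomness. Then $R$ rounds can be simulated with $2R\lceil\log N\rceil$ bits. If the empirical distribution of play is an $\varepsilon$-CE with probability at least $2/3$ in every game, it follows that

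$$R\ge\frac{\mathrm{CC}(N,\varepsilon)}{2\lceil\log N\rceil}.$$

This holds even when the two learning rules are designed together.

**Correlated versus coarse correlated equilibrium.** A coarse correlated equilibrium is only required to resist constant maps $\phi$. Simulating multiplicative weights as in Lemma 9 gives the folklore $\mathrm{poly}(\log N,1/\varepsilon)$-bit protocol for it. At $\varepsilon=(\log N)^{-2}$, coarse correlated equilibrium thus costs $\mathrm{polylog}\,N$ bits, while correlated equilibrium costs $N^{\Omega(1)}$ bits by Theorem 1(b).

**Swap regret.** Fix $\gamma\in(0,1)$. Suppose $\varepsilon\ge(\log N)^{-1+\gamma}$ is below a sufficiently small constant depending on $\gamma$. Lemma 9 and Theorem 1(a) show that any learner with average swap regret $\varepsilon$ after $R$ rounds satisfies

$$(R\log N/\varepsilon)^{O(1)}\ge(\log N)^{\Omega(\gamma/\varepsilon)}.$$

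Hence $R\ge(\log N)^{\Omega(\gamma/\varepsilon)}$. This improves the $2^{\Omega(1/\varepsilon)}$ lower bound of [PR24] in this range, and matches the algorithms of [PR24, DDFG24] up to the constant in the exponent.

## 7. What remains open

Theorem 1 determines the complexity only up to constants in the exponent. It also leaves a factor of $(\log\log N)^2$ in the exponent near $\varepsilon=1/\log N$.

Part (b) gives a small power of $N$, so it does not subsume the linear bound of [GK17] at accuracy $O(N^{-3})$. Whether inverse-polynomial accuracy requires nearly $N^2$ bits is not resolved here.
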